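\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem*{organization}{Organization}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\hig}{\mathcal{H}iggs}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
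\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\J}{\overline{J}}

\begin{document}
\title{Construction of the Poincar\'e sheaf on the full stack of Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective complex curve of genus $g$, let $\hig$ be the stack of rank $r$ Higgs bundles with values in a line bundle $L$ of degree $l>0$, and let $H$ be the Hitchin base. We extend the Poincar\'e line bundle to a maximal Cohen--Macaulay sheaf on all of $\hig\times_H\hig$, with no stability condition on either factor and no condition on the spectral curve. In rank two we do this for every $L$ with $l\ge 2g-1$, which removes the semistability hypothesis from a theorem of Mao Li. In arbitrary rank we do it for the canonical bundle $K$, for $L=K(D)$ with $D$ reduced and effective (hence for every $L$ with $l\geq 4g-3$), and for very general $L$ of each degree $l\geq 2g-1$.
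\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Poincar\'e sheaf}
We work over $\C$ and write $\lambda=\det R\Gamma$. Let $C$ be a connected reduced projective planar curve, $\J$ the stack of rank one torsion free sheaves on $C$, and $J\subset\J$ the stack of line bundles. The formula
\begin{equation}\label{poincare}
\cP(E,F)=\lambda(E\otimes F)\otimes\lambda(E)^{-1}\otimes\lambda(F)^{-1}\otimes\lambda(O_C)
\end{equation}
defines the Poincar\'e line bundle on $J\times\J\cup\J\times J$. Arinkin \cite{A} extended it to a maximal Cohen--Macaulay (MCM) sheaf on $\J\times\J$ for integral $C$, and his construction applies to reduced curves as well \cite{MRV,Li}.

Now let $X$ be a smooth projective curve of genus $g$ with canonical bundle $K$, let $r\ge2$, and let $L$ be a line bundle of degree $l$. Let $\hig\to H$ be the Hitchin fibration for rank $r$ Higgs bundles with values in $L$. Its fibers over reduced spectral curves are the stacks $\J$. Li \cite{Li} asks whether Arinkin's sheaf has an MCM extension to $\hig\times_H\hig$.

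The Hilbert scheme construction of \cite{A} reaches the pairs in which one Higgs field is generically regular; see \cite{Li} and, for higher rank, \cite{Fang}. Li \cite{Li0,Li} went beyond this locus for $r=2$ and $l\geq 2g-1$, and obtained the sheaf on $\hig\times_H\hig_{ss}$. The sheaf is the expected kernel of the Dolbeault geometric Langlands correspondence \cite{PT}; Toda's results \cite{T1,T2} on that correspondence use it over reduced spectral curves. For a Beauville--Mukai system on a general polarized K3 surface, Bai \cite{Bai} constructs an MCM extension by deformation.

\subsection{Main result and the organization of the paper}
Throughout the paper we assume
\begin{equation}\label{standing}
l\ge\max(1,2g-1),\qquad\text{or}\qquad L=K\text{ and }g\ge2 .
\end{equation}
The condition $l\geq1$ only discards degenerate cases on $\PP^1$ in which no spectral curve is integral.

\begin{theorem}\label{main}
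Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $r=2$;
\item[(b)] $r$ is arbitrary and $L=K(D)$, where $D\ge0$ is a reduced divisor;
\item[(c)] $r$ is arbitrary, $l\geq 2g-1$, and $L$ is very general in $\Pic^l(X)$.
\end{enumerate}
Then the Poincar\'e line bundle extends uniquely to a maximal Cohen--Macaulay sheaf $\cP$ on $\hig\times_H\hig$. This sheaf is flat over the smooth locus of either factor.
\end{theorem}

The smooth locus contains $\hig_{ss}$ if $l>2g-2$, and contains the stable locus if $L=K$. So (a) answers Li's question in the setting of \cite{Li}, and restricts to his theorem on $\hig\times_H\hig_{ss}$. Case (b) includes $L=K$ and every $L$ with $l\ge 4g-3$.

\begin{remark}
One expects the theorem under \eqref{standing} alone. The cases we do not reach have $r\ge3$, $g\geq 2$ and $2g-1\le l\le 4g-4$, with $L$ in a countable union of proper closed subsets of $\Pic^l(X)$.
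\end{remark}

\begin{organization}
In 1.3 we state Arinkin's theorem in the form we need, and in 1.4 we split case (b) into two statements. Section 2 collects facts on Cohen--Macaulay sheaves, Hodge modules and determinants. Section 3 introduces Higgs bundles with simple poles and the fundamental diagram. Section 4 proves the vanishing result for that diagram, and Section 5 deduces Theorem \ref{main}.
\end{organization}

\subsection{Review of the Poincar\'e sheaf for reduced curves}
The following is proved in \cite[\S\S4--5]{A} for integral curves. For reduced curves, families and the whole stack $\J$, see \cite[\S4]{MRV}, \cite[\S1.3]{Li} and \cite[Theorem 2.19]{T1}.

\begin{theorem}\label{arinkin}
Let $C\to T$ be a flat family of connected reduced projective curves inside a smooth family of surfaces.
\begin{enumerate}
\item[(1)] $J$ is dense in every fiber of $\J\to T$. The line bundle \eqref{poincare} extends to a sheaf $\cP$ on $\J\times_T\J$ which is flat over both factors, has MCM fibers, and commutes with base change.
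\item[(2)] Let $N$ be a line bundle on $C$ and $I$ the ideal of a union of disjoint sections $z$. Then
$\cP(N\otimes I^\vee,F)\simeq\cP(N,F)\otimes\bigotimes_z F|_z$ as sheaves in the variable $F\in\J$.
\end{enumerate}
\end{theorem}

Part (2) is Arinkin's Hilbert scheme formula at a reduced subscheme.

\subsection{Motivation of the construction and a reformulation}
At a smooth point of the first factor, the MCM property can be tested on a slice, and we take a slice of diagonal Higgs fields. Langlands duality predicts that $\cP$ restricts there to the classical limit of Laumon's Eisenstein series \cite{Lau}. This should be Cohen--Macaulay because it comes from a Hodge module, a principle used by Ginzburg \cite{Gi} for the commuting variety.

Very unstable bundles are singular points of $\hig$. They become smooth points once the Higgs field is allowed many poles of rank one. For a reduced divisor $\Sigma$, let $\hig_\Sigma$ be the stack of triples
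\[
(A,B,\phi),\qquad A\subset B,\quad B/A\simeq O_\Sigma,\quad \phi:A\to B\otimes L,
\]
where $A$ and $B$ are vector bundles of rank $r$. It has a Hitchin map to
$H_\Sigma=\bigoplus_{i=1}^rH^0(L^i(\Sigma))$. In 3.2 we define a sheaf $\cP_\Sigma$ on
$\cX_\Sigma=\hig_\Sigma\times_{H_\Sigma}\hig_\Sigma$ by pushing forward Arinkin's sheaf from the locus of reduced curves.

\begin{definition}
A pair $A\subset B$ is \emph{good} if $\cP_\Sigma$ is MCM at every point $((A,B,\phi),F)$ of $\cX_\Sigma$. For $\Sigma=0$ we call the bundle $A=B$ good.
\end{definition}

We must show that all bundles are good. In case (b) this follows from two theorems.

\begin{theorem}\label{base}
Let $L=K(D)$ with $D\geq 0$ reduced. Let $\Lambda_1,\dots,\Lambda_r$ be line bundles of degree at least $2g+2$, and let $\Sigma_i\in|\Lambda_i^2|$ be such that $D+\sum\Sigma_i$ is reduced. Then the pair $\bigoplus\Lambda_i^{-1}\subset\bigoplus\Lambda_i$ defined by the $\Sigma_i$ is good.
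\end{theorem}

\begin{theorem}\label{descent}
If $A\subset B$ is good and $\deg\Sigma\ge 2r-1$, then $A$ is good.
\end{theorem}

Cases (a) and (c) will be deduced from (b).

\section{Preliminaries}

\subsection{Cohen--Macaulay sheaves}
The stacks in this subsection are Gorenstein and locally of finite type, and local statements are read on smooth charts. We use the following standard facts. An MCM sheaf is the direct image of its restriction to any open set whose complement has codimension at least $2$. Its pullback along a local complete intersection (lci) morphism is MCM and equals the derived pullback. It is flat over any smooth base over which the ambient stack is flat. Finally, if $\cF$ is MCM on the punctured spectrum $S^\circ$ of a Gorenstein local ring of dimension $c$, local duality gives
\begin{equation}\label{punctured}
H^i(S^\circ,\cF)=0\iff H^{c-1-i}(S^\circ,\cF^\vee)=0\qquad(1\le i\le c-2).
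\end{equation}

The next lemma is a Lefschetz argument in the style of \cite{SGA}.

\begin{lemma}\label{slice}
Let $\iota:Y_0\to Y$ be an lci morphism, $Z\subset Y$ a closed subset with $\operatorname{codim}\iota^{-1}(Z)\ge3$, and $j$ the inclusion of $Y\setminus Z$. Let $\cF$ be MCM on $Y\setminus Z$. If $\iota^*\cF$ has an MCM extension to $Y_0$, then $j_*\cF$ is MCM along $\iota(Y_0)$.
\end{lemma}

\begin{proof}
Factor $\iota$ locally as a regular embedding followed by a smooth map. By induction we may assume that $Y_0$ is a Cartier divisor $t=0$. Near $Y_0$ the set $Z$ has codimension at least $3$, so $j_*\cF$ and $R^1j_*\cF$ are coherent \cite[VIII.2.3]{SGA}. The hypothesis gives $R^1j_*(\cF/t\cF)=0$. Thus $t$ is surjective on $R^1j_*\cF$, which therefore vanishes near $Y_0$. Hence $j_*\cF/t\,j_*\cF=j_*(\cF/t\cF)$, and this sheaf is MCM on $Y_0$.
\end{proof}

\begin{lemma}\label{bundle}
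Let $p:Y'\to Y$ be a $\PP^s$-bundle and $\cG$ an MCM sheaf on $Y'$. Then $H^i_y(Rp_*\cG)=0$ for all $y\in Y$ and $i<\dim O_{Y,y}$. In particular $p_*\cG$ is MCM wherever the higher direct images vanish.
\end{lemma}

\begin{proof}
The derived dual of $Rp_*\cG$ is $Rp_*(\cG^\vee\otimes\omega_p)[s]$, which lies in $D^{\le0}$. Apply local duality.
\end{proof}

\subsection{Hodge modules}
We use right $\mathcal D$-modules. For a mixed Hodge module $M$ on a smooth variety $W$, let $\gr M$ be the coherent sheaf on $T^*W$ defined by the Hodge filtration. By Saito \cite{S1,S2}, the functor $\gr$ is exact, $\gr M$ is Cohen--Macaulay of dimension $\dim W$, and its Grothendieck dual is $\gr(\mathbb DM)\otimes\omega_W^{-1}[\dim W]$ up to the sign involution of $T^*W$.

Let $p:\cB\to W$ be projective, with $\cB$ smooth of dimension $n$, and let $\partial\subset\cB$ be a simple normal crossing divisor. Let $\chi$ be a rank one local system on $\cB\setminus\partial$ with $\chi^2=1$, and let $\cA_*$ be its Deligne extension with residues in $[0,1)$. Let $\partial'$ be a union of components of $\partial$ around which $\chi$ has trivial monodromy. Denote by $M_{\partial'}$ the extension of $\chi[n]$ by $!$ along $\partial'$ and by $*$ along the other components. The filtered logarithmic comparison theorem and the strictness of direct images (\cite[\S\S2--3]{S2}; see also \cite{Wu}) give
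\begin{equation}\label{saito}
\gr\mathcal H^ip_*M_{\partial'}\simeq R^ip_*\bigl(\Omega^\bullet_{\cB}(\log\partial)[n]\otimes\cA_*(-\partial')\bigr),
\end{equation}
compatibly with the maps induced by shrinking $\partial'$. The complex on the right lives on the total space of $p^*T^*W$, and its differential is the wedge product with the tautological one-form.

We also need the vanishing theorem of Davis and Vilonen \cite[Theorem 1.3]{DV}. For integral twists it reads: \emph{if $M$ is a mixed Hodge module on a complete flag variety and $\cN$ is an ample line bundle, then $H^i(F_kM\otimes\cN)=0$ for all $i>0$ and all $k$.} Let $O(\rho)$ be the square root of the anticanonical bundle of a flag variety.

\begin{proposition}\label{dv}
Let $U$ be smooth, $Fl$ the flag variety of a reductive Lie algebra $\mathfrak g$, and $W=U\times Fl$. Let $\mu:T^*W\to T^*U\times\mathfrak g^*$ be given by the moment map. For every mixed Hodge module $M$ on $W$, the complex $R\mu_*(\gr M\otimes O(\rho))$ is zero or a Cohen--Macaulay sheaf of pure dimension $\dim W$.
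\end{proposition}

\begin{proof}
We may assume that $U$ is closed in $\mathbf A^N\subset\PP^N$. Push $M$ forward to a mixed Hodge module $M'$ on $\PP^N\times Fl$. Apply the theorem of Davis and Vilonen to the pullback of $M'$ to the product of $Fl$ with the flag variety of $GL_{N+1}$. This gives $H^{>0}(F_kM'\otimes(O(e)\boxtimes O(\rho)))=0$ for $e\gg0$. Hence $F_kM'\otimes O(\rho)$ has no higher direct images on $\PP^N$. Over $\mathbf A^N$ the $O$-module $\gr M$ is a direct summand of $\gr M'$, so our complex is a sheaf. The same holds for $\mathbb DM$, and Grothendieck duality finishes the proof.
\end{proof}

\subsection{Determinants of cohomology}
In computations with line bundles we use additive notation and ignore constant lines. Let $\langle\ ,\ \rangle$ be Deligne's bilinear pairing \cite{De}, so that $\langle Z,N\rangle=\sum_{z\in Z}N_z$ for a reduced divisor $Z\subset X$. For families $B$, $B'$ of vector bundles on $X$ of ranks $b$, $b'$,
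\begin{equation}\label{deligne}
\begin{aligned}
\lambda(B\otimes B')&=b'\lambda(B)+b\lambda(B')+\langle\det B,\det B'\rangle,\\
\lambda(B^\vee)&=\lambda(B)+\langle K,\det B\rangle .
\end{aligned}
\end{equation}
Let $\Bun$ be the stack of rank $r$ bundles $B$. The Picard group of each of its components is generated by $\lambda(B)$ and by pullbacks along $B\mapsto\det B$ from the Picard stack of $X$ \cite{BH}. The symbol $\equiv$ will mean isomorphism up to tensoring with a line bundle pulled back from $\Bun$ through $B$.

\section{Moduli of Higgs bundles with simple poles}

\subsection{The Hitchin fibration}
Put $m=\deg\Sigma$. The stack $\Bun_\Sigma$ of pairs $A\subset B$ is a $(\PP^{r-1})^m$-bundle over $\Bun$. Write $\xi_x=(B/A)_x$ for $x\in\Sigma$, and $\xi=\bigotimes\xi_x$. Then $\omega_{\Bun_\Sigma}\equiv\xi^{-r}$. The Hitchin map $h:\hig_\Sigma\to H_\Sigma$ takes the characteristic polynomial of $\phi$, viewed as a rational Higgs field on $B$. The following dimension count is modeled on the case $m=0$; compare \cite{CL}.

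\begin{proposition}\label{flat}
\begin{enumerate}
\item[(1)] $\hig_\Sigma$ is a local complete intersection with $\omega_{\hig_\Sigma}\equiv O$. The map $h$ is flat of relative dimension
$\delta=l\binom r2+r(g-1)+m(r-1)$.
\item[(2)] If $l>2g-2$ and $x\notin\Sigma$, then $\phi(x)$ is regular at every generic point of $h^{-1}(0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For nilpotent $\phi$, the generic kernels of the powers of $\phi$ define filtrations of $A$ and $B$ by subbundles. Stratify $h^{-1}(0)$ by the ranks $r_i$ and degrees of the graded pieces, and by the step in which each $\xi_x$ occurs. The deformation complex of a stratum is $[\mathfrak p\to\mathfrak n]$. Here $\mathfrak p$ is the sheaf of filtered endomorphisms of the pair, and $\mathfrak n$ is the sheaf of maps $A\to B\otimes L$ lowering the filtration. Generically $\phi$ is a Richardson element for $\mathfrak p$, so the differential is generically surjective and $\mathbb H^2=0$. The stratum therefore has dimension $\chi(\mathfrak n)-\chi(\mathfrak p)$.

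For $m=0$ this number is $l\sum_{i<j}r_ir_j+(g-1)\sum r_i^2$. A pole in step $j$ raises $\chi(\mathfrak n)$ by $\sum_{i<j}r_i$ and lowers $\chi(\mathfrak p)$ by $\sum_{i\ge j}r_i-1$. So the dimension is
\[
\delta-(l-2g+2)\sum_i\binom{r_i}2\le\delta .
\]
By scaling $\phi$, all fibers of $h$ have dimension at most $\delta$.

Locally $\hig_\Sigma$ is the zero locus of a section of a vector bundle on a smooth stack, with expected dimension $\dim\Bun_\Sigma+\chi(A^\vee\otimes B\otimes L)=\delta+\dim H_\Sigma$. The one exception is $L=K$, $m=0$. There $\dim H_\Sigma$ is larger by one, and one equation vanishes identically by the residue theorem. This proves (1), since $\lambda(A^\vee\otimes B\otimes L)\equiv\xi^{-r}$.

If $l>2g-2$, only the strata with all $r_i=1$ have dimension $\delta$. On these, $\phi(x)$ is irregular exactly when one of the maps between consecutive graded pieces vanishes at $x$. Imposing this lowers $\chi(\mathfrak n)$ by one, which proves (2).
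\end{proof}

\subsection{Spectral curves}
Let $\pi:S\to X$ be the $\PP^1$-bundle obtained by adding a section $X_\infty$ to the total space of $L$. Put $O(1)=O(X_\infty)$. Let $v\in H^0(O(1))$ and $w\in H^0(\pi^*L(1))$ be equations of $X_\infty$ and of the zero section, and let $s$ be an equation of $\Sigma$. A point $(h_i)\in H_\Sigma$ defines the curve
\[
C=\{sw^r+h_1w^{r-1}v+\dots+h_rv^r=0\}.
\]
It is smooth along $X_\infty$ and meets $X_\infty$ transversally in $\Sigma$. It is connected, because $\pi_*O_C$ is an extension of $O_X$ and line bundles of negative degree. The bundle $L^r(\Sigma)$ is globally generated, so the general $C$ is smooth by Bertini's theorem.

A multiple component of $C$ cannot meet $X_\infty$. So $C$ is nonreduced only if its polynomial is $P_1^2P_2$, where $P_1$ has degree $k\geq 1$ and no poles. Such polynomials depend on at most $\sum_{i\le k}h^0(L^i)+\sum_{i\le r-2k}h^0(L^i(\Sigma))$ parameters. Hence
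\begin{equation}\label{codim}
\operatorname{codim}\{C\text{ nonreduced}\}\ge h^0(L^r(\Sigma))=rl+m+1-g\ge m+2 .
\end{equation}

A point $(A,B,\phi)$ defines a sheaf $E$ on $C$ by
\[
0\to\pi^*(A\otimes L^{-1})(-1)\xrightarrow{w-v\phi}\pi^*B\to E\to0,
\]
and $B=R\pi_*E$, $A=R\pi_*E(-1)$. Conversely, Beilinson's resolution on the $\PP^1$-bundle $S$ recovers this sequence from $E$. Thus, over reduced curves, $\hig_\Sigma$ is the open substack of $\J$ where $R\pi_*E$ and $R\pi_*E(-1)$ are vector bundles. We use the same letter for a triple and its sheaf.

We define $\cP_\Sigma$ as the direct image of the sheaf of Theorem \ref{arinkin} from the locus of reduced curves. The stack $\cX_\Sigma$ is Gorenstein. The pairs of line bundles on reduced curves form a smooth open substack whose complement has codimension at least $2$. So $\cX_\Sigma$ is normal, $\cP_\Sigma$ is reflexive, and $\cP_\Sigma$ is the only possible MCM extension of \eqref{poincare}.

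The transpose $E^*=(B^\vee,A^\vee,\phi^t)$ corresponds to the sheaf $E^\vee(r-1)\otimes\pi^*L^{r-1}(\Sigma)$. Since \eqref{poincare} is symmetric and bilinear on line bundles, we have
\begin{equation}\label{dual}
\cP_\Sigma(E^*,F)\simeq\cP_\Sigma(E,F)^\vee\otimes\xi_F^{\,r-1}\otimes\langle L^{r-1}(\Sigma),\det B_F\rangle ,
\end{equation}
and likewise in the other variable.

\begin{lemma}\label{goodness}
A pair is good as soon as $\cP_\Sigma$ is MCM at all points $((A,B,0),F)$. Goodness is preserved by tensoring with a line bundle on $X$. A pair which degenerates to a good pair is good.
\end{lemma}

\begin{proof}
The non-MCM locus is closed. It is stable under simultaneous scaling of the two Higgs fields and, by bilinearity, under tensoring either factor with a line bundle on $X$.
\end{proof}

\subsection{The fundamental diagram}\label{diagram}
From here to the end of 5.1 we keep the notation of Theorem \ref{base}, with $\Sigma=\sum\Sigma_i$. Put
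\[
\fa=\bigoplus_iH^0(L(\Sigma_i)),\qquad
E_a=\Bigl(\bigoplus\Lambda_i^{-1},\ \bigoplus\Lambda_i,\ \operatorname{diag}(a_i)\Bigr)\quad(a\in\fa),
\]
and let $R=\fa\times_{H_\Sigma}\hig_\Sigma$. A point of $R$ consists of $a$ and a triple $F=(A,B,\psi)$ with eigenvalues $a_1,\dots,a_r$.

Fix degrees $\mathbf d=(d_1,\dots,d_r)$. Let $\cQ$ be Laumon's stack \cite{Lau} of chains of injective maps of sheaves
\[
B_1\xrightarrow{n_1}B_2\xrightarrow{n_2}\cdots\to B_r=B,
\]
where $B_k$ is a vector bundle of rank $k$ and degree $d_k$. It is projective over $\Bun$. Put $B_0=0$ and $N_k=\det B_k\otimes(\det B_{k-1})^{-1}$.

The deformation complex $\bigoplus\mathcal End(B_k)\to\bigoplus\mathcal Hom(B_k,B_{k+1})$ is generically surjective, so its $\mathbb H^2$ vanishes after any twist. Therefore $\cQ$ is smooth, of dimension $\mathrm{const}-2\sum_{k<r}d_k$ for fixed $d_r$. For the same reason, restriction to the points of $D+\Sigma$ is a smooth map
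\[
ev:\cQ\to[V/G]^{D+\Sigma},\qquad V=\prod_{k<r}\operatorname{Hom}(\C^k,\C^{k+1}),\quad G=\prod_{k\le r}GL_k .
\]

Choose a quasi-compact open substack $\mathcal U$ of the degree $d_r$ component of $\Bun$, with complement of codimension at least $2$. Choose a large divisor $\Gamma$ disjoint from $D+\Sigma$, and let $U$ be the smooth variety of bundles in $\mathcal U$ trivialized along $\Gamma$. We pull $\cQ$, $R$ and $\Bun_\Sigma$ back to $U$, keeping the names $\cQ$ and $R$ and writing $U_\Sigma$ for the last one. All constructions below are equivariant for changes of trivialization, so they descend to $\mathcal U$.

Let $W\to U_\Sigma$ be the bundle of complete flags in the fibers $B_x$, $x\in D$. Let $O(\rho)$ be the product of the inverse determinants of all proper steps of these flags. Then $\omega_W\equiv O(-2\rho)\otimes\xi^{-r}$.

\begin{construction}
Let $\cB^\circ\subset\cQ\times_UW$ be the locally closed subscheme defined by:
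\begin{enumerate}
\item[(i)] for $x\in D$, each $B_{k,x}$ maps isomorphically onto the $k$-th step of the flag;
\item[(ii)] for $x\in\Sigma_i$, the sequence $0\to B_{i-1,x}\to B_{i,x}\to\xi_x\to0$ is exact.
\end{enumerate}
The condition at $x$ defines a smooth $G$-stable subvariety $V^\circ_x$ of $V\times Fl$ or of $V\times\PP^{r-1}$. Choose an equivariant projective log resolution of its closure which is an isomorphism over $V_x^\circ$. Pulling these back along $ev$ gives a smooth variety $\cB\supset\cB^\circ$ and a projective map $p:\cB\to W$. The boundary $\partial=\partial_D+\partial_\Sigma$ has simple normal crossings; its two parts come from the points of $D$ and of $\Sigma$. Put $n=\dim\cB$.
\end{construction}

\begin{construction}
Let $\cY\to U_\Sigma$ be the vector bundle of maps $\psi:A\to B\otimes L(\Gamma)$. Then $R$ is closed in $\fa\times\cY$. Let $\cT\to W$ be the vector bundle of pairs $(a,\psi)$ such that:
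\begin{itemize}
\item for $x\in D$, $\res_x\psi$ preserves the flag, with successive eigenvalues $\res_xa_k$;
\item for $x\in\Sigma_i$, $\operatorname{tr}\res_x\psi=\res_xa_i$.
\end{itemize}
By Serre duality $\cT$ is an extension of the trivial bundle $\fa$ by $T^*W$. Forgetting the flags gives a proper map $\mu:\cT\to\fa\times\cY$.
\end{construction}

Locally on $W$, trivialize the lines $\xi_x$ and the graded pieces of the flags. Serre duality then makes $\psi$ a covector on $W$. By (i) and (ii), $N_k$ is trivialized along $D+\Sigma_k$. This defines a map $q_k$ from $\cB^\circ$ to a torsor under the generalized Jacobian of $(X,D+\Sigma_k)$, on which $a_k\in H^0(K(D+\Sigma_k))$ is an invariant one-form. Put
\[
\theta=p^*\psi-\sum_kq_k^*a_k .
\]
The conditions on the residues say that $\theta$ does not depend on the trivializations. Invariant forms on a semiabelian variety are logarithmic, and so are their pullbacks. Thus $\theta$ is a section of $\Omega^1_\cB(\log\partial)$ over the total space $p^*\cT$. Let $\cZ$ be its zero scheme. The fundamental diagram is
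\begin{equation}\label{fundamental}
\cZ\hookrightarrow p^*\cT\xrightarrow{\ p\ }\cT\xrightarrow{\ \mu\ }\fa\times\cY\hookleftarrow R .
\end{equation}
By Proposition \ref{flat}, $\dim R=\dim W+\dim\fa$. This is also the expected dimension of $\cZ$.

Let $\cB^{\circ\circ}\subset\cB^\circ$ be the open set where all $n_k$ are injective on the fibers over $D+\Sigma$.

\begin{lemma}\label{zeros}
\begin{enumerate}
\item[(1)] On $\cZ$ the map $\psi$ has no pole along $\Gamma$, and
\begin{equation}\label{flageq}
(\psi-a_k)B_k\subset B_{k-1}\otimes L(\Sigma)\qquad(1\le k\le r).
\end{equation}
So $\cZ$ maps to $R$. Over $\cB^{\circ\circ}$ these conditions define $\cZ$ as a scheme.
\item[(2)] A point of $\cZ$ at which $\res_x\psi$ is regular for all $x\in D$ does not lie on $\partial_D$.
\item[(3)] For general $a$, the fiber $\cZ_a$ lies over $\cB^{\circ\circ}$.
\end{enumerate}
\end{lemma}

\begin{proof}
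(1) Consider the injective map of sheaves on $X$
\[
\bigoplus_{k<r}\mathcal Hom(B_{k+1},B_k)\longrightarrow\bigoplus_{k<r}\mathcal End(B_k)\oplus\mathcal End(B)(\Gamma),\qquad
(m_k)\mapsto(n_{k-1}m_{k-1}-m_kn_k).
\]
By Serre duality, the relative cotangent space of $ev$ is $H^0$ of its cokernel twisted by $L(\Sigma)$. The image of $\theta$ in this space is the class of
$(a_2-a_1,\dots,a_r-a_{r-1},\psi-a_r)$. This holds on $\cB^\circ$ by definition, and hence on $\cB$. The class vanishes exactly when there are maps $m_k:B_{k+1}\to B_k\otimes L(\Sigma)$, necessarily unique, with $\psi|_{B_1}=a_1$ and
\begin{equation}\label{quiver}
n_km_k=(\psi-a_{k+1})|_{B_{k+1}},\qquad m_kn_k=(\psi-a_{k+1})|_{B_k}.
\end{equation}
These are the stated conditions. The part of $V_x^\circ$ where all $n_k$ are injective is a single $G$-orbit. So on $\cB^{\circ\circ}$ the relative tangent vectors span the tangent space, and there are no further equations.

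(2) The product $\prod_{j>k}\res_x(\psi-a_j)$ factors through $B_{k,x}$. It has rank at least $k$ when $\res_x\psi$ is regular. So $B_{k,x}\to B_x$ is injective.

(3) Part (2) handles the points of $D$. Let $x\in\Sigma_i$. For general $a$ the residue $c=\res_xa_i$ is nonzero and the values $a_k(x)$, $k\ne i$, are distinct. On the formal disc at $x$, split $B_k=B_k'\oplus B_k''$ according to the eigenvalues $0$ and $c$ of the residue of $\psi$. Then $B_k''$ has rank one for $k\ge i$ and is zero for $k<i$. By \eqref{quiver}, $n_k$ is invertible on $B''_k$ for $k\ge i$, and $n_{i-1}$ maps $B_{i-1}$ isomorphically onto $B'_i$. Since $\res_x\psi$ kills $A$, the image of $A$ in $B_x$ is $B'_{r,x}$. So (ii) holds, and our point lies over $\cB^\circ$.

Trivialize the fibers $B_{k,x}$. For $k\ne i-1$, vary $n_k(x)$ by a map $B'_{k,x}\to B'_{k+1,x}$. This preserves (ii) and the identification $N_{i,x}=\xi_x$, and it lifts to a tangent vector because $ev$ is smooth. By \eqref{quiver} and the residue theorem, the value of $\theta$ on this vector is, up to sign, the trace pairing of the variation with $\res_xm_k$. Hence $m_k$ has no pole on $B'_{k+1}$. Now $\psi$ is holomorphic on $B'_r$ with distinct eigenvalues at $x$, and the argument of (2) applies to the chain $B'_\bullet$.
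\end{proof}

\section{A cohomological vanishing result}

\subsection{The statement}
Let $\cA=\bigotimes_i\langle\Lambda_i,N_i\rangle$. By (ii), the bundle $\cA^2\otimes\xi^{-1}$ has a canonical nowhere vanishing section $u$ on $\cB^\circ$. After trivializing $\xi$ locally on $U_\Sigma$, the square roots of $u$ define a local system $\chi$ with $\chi^2=1$. Its Deligne extension is $\cA_*=\cA(-\lceil\frac12\operatorname{div}u\rceil)$. Let $\partial^{ev}\supset\partial_D$ be the union of the components of $\partial$ along which $u$ has even order. Put
\[
\cA_!=\cA_*(-\partial^{ev})=\cA_*^{-1}(-\partial)\otimes\xi,\qquad \cA_\sharp=\cA_*(-\partial_D).
\]
For $?\in\{!,\sharp,*\}$ define a complex on $\fa\times\cY$ by
\[
\cE_?=R(\mu p)_*\Bigl(\bigl(\Omega^\bullet_\cB(\log\partial),\theta\wedge\bigr)[n]\otimes\cA_?\otimes O(\rho)\Bigr).
\]
There are natural maps $\cE_!\to\cE_\sharp\to\cE_*$. By Lemma \ref{zeros} all three complexes are supported on $R$.

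\begin{lemma}\label{mainlemma}
The maps $\cE_!\to\cE_\sharp\to\cE_*$ are isomorphisms. Their common value $\cE$ is an MCM sheaf on $R$, and $\cE^\vee\equiv\cE\otimes\xi^{r-1}$.
\end{lemma}

\subsection{A topological estimate}
The dimension count in Step 2 below adapts Kuznetsov's proof that Laumon's resolution is small \cite{Ku}.

\begin{lemma}\label{topology}
The $!$- and $*$-extensions of $\chi$ across $\partial_\Sigma$ have the same direct image on $\cQ\times_UW$, for either choice of extension across $\partial_D$. The complex $R(p|_{\cB^\circ})_*\chi[n]$ lies in perverse degrees $\le0$.
\end{lemma}

\begin{proof}
\emph{Step 1: cleanness along $\Sigma$.} By smooth base change and the K\"unneth formula, it suffices to show for $x\in\Sigma_i$ that the local system of square roots of $u$ extends cleanly from $V_x^\circ$ to its closure. View a point of the closure as a representation $B_{1,x}\to\dots\to B_{r,x}\to\xi_x$ of a quiver with $r+1$ vertices, and decompose it into intervals $[b,c]$. Scaling one interval fixes the point. It acts on the line $N_{i,x}\otimes\xi_x^{-1}$ with weight
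\[
\mathbf 1_{b=i}-\mathbf 1_{c=i-1}-\mathbf 1_{c=r+1}\in\{0,\pm1\}.
\]
All these weights vanish exactly when (ii) holds. So a point outside $V_x^\circ$ is fixed by a copy of $\mathbf G_m$ along whose orbits the local system has monodromy $-1$. The stalk of the $*$-extension at such a point is zero.

\emph{Step 2: a semismall map.} Let $P\to W$ be the projective scheme of tuples of line subsheaves of $\bigwedge^kB$ of degree $d_k$, for $k<r$. Let $P^\circ\subset P$ be the locus where, at each $x\in D$, these are subbundles and give the Pl\"ucker lines of the flag. The sheaves $\det B_k$ define a map $\kappa:\cB^\circ\to P^\circ$, which extends to a proper map $\cB\setminus\partial_D\to P^\circ$. We claim that the locus where the fibers of $\kappa$ have dimension at least $f$ has dimension at most $n-2f$.

Let $\bar B_k$ be the saturation of $B_k$ in $B$. For $q\le k$ and $z\in X$, let $c_{kq}(z)$ be the colength at $z$ of the image of $B_k\cap\bar B_q$ in $\bar B_q/\bar B_{q-1}$. Put $e_{kq}=c_{kq}-c_{k+1,q}\ge0$ for $k<r$. For $x\in\Sigma_i$, let $i'\le i$ be the least index with $\bar B_{i'}\not\subset A$ at $x$. Stratify $\cB^\circ$ by these data, letting the points $z\notin D+\Sigma$ with some $e_{kq}(z)\neq0$ move. Let $t$ be the number of those points. Below, $\sum$ runs over $k$, $q$ and $z$.

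We have $\sum_{k<r}(\deg\bar B_k-d_k)=\sum(k-q+1)e_{kq}(z)$. The hyperplanes in $B_x$ with a given $i'$ form a family of dimension $r-i'$. So the image of a stratum has dimension at most
\[
n-2\sum(k-q+1)e_{kq}(z)+t+\sum_{x\in\Sigma}(i-i').
\]
Given $\bar B_\bullet$ and $B_{k+1}$, the sheaf $B_k\subset B_{k+1}\cap\bar B_k$ is described at $z$ by a triangular matrix whose diagonal entries have orders $e_{kq}(z)$. It depends on $\sum_q(k-q)e_{kq}(z)$ parameters.

At $x\in\Sigma_i$ we also need $B_{i-1}\subset A$. Let $\gamma_x$ be the number of $q\in[i',i-1]$ with $c_{i-1,q}(x)=0$. For a fixed chain, each such $q$ gives a vector of $B_{i-1}$ whose value lies in $\bar B_{q,x}\setminus\bar B_{q-1,x}$. These vectors impose $\gamma_x$ independent conditions on the hyperplane. The automorphisms of $\bar B_\bullet$ on the formal disc act transitively on the hyperplanes with given $i'$. So for a fixed hyperplane the condition has codimension at least $\gamma_x$ among chains. The fibers of the stratum thus have dimension at most $\sum(k-q)e_{kq}(z)-\sum_x\gamma_x$.

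Finally $\gamma_x+\sum_{k,q}e_{kq}(x)\ge i-i'$. Hence the dimension of the image plus twice the dimension of a fiber is at most
\[
n-2\sum e_{kq}(z)+t+\sum_{x\in\Sigma}(i-i'-2\gamma_x)\le n .
\]
This proves the claim. It follows that $R\kappa_!\chi[n]$ lies in perverse degrees $\le0$, and dually that $R\kappa_*\chi[n]$ lies in perverse degrees $\geq0$. By Step 1 the two agree. So they are a pure perverse sheaf $M$ on $P^\circ$.

\emph{Step 3: the direct image to $W$.} For any $x\in X$, the line bundle $\cN_x=\bigotimes_{k<r}(\det B_k)_x^{-1}$ is relatively ample on $P$. Indeed, after embedding $\bigwedge^kB$ in a sum of copies of one very positive line bundle, this is the ampleness of the dual Picard bundle \cite[VII.2.2]{ACGH}.

If $D\ne0$, then $P^\circ$ is the nonvanishing locus of a section of $\bigotimes_{x\in D}\cN_x$ on a closed subscheme of $P$. So $P^\circ$ is affine over $W$, and Artin's vanishing theorem applies \cite[4.1.1]{BBD}.

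If $D=0$, then $P^\circ=P$. On $\cB^\circ$ we have $N_{i,x}\simeq\xi_x$ for $x\in\Sigma_i$, and the class $c_1(N_{i,x})$ does not depend on $x\in X$. So $\kappa^*c_1(\cN_x)=0$ locally over $W$, and $c_1(\cN_x)$ acts by zero on $M$. By the relative hard Lefschetz theorem \cite[6.2.10]{BBD}, the direct image of $M$ on $W$ is perverse.
\end{proof}

\subsection{Proof of Lemma \ref{mainlemma}}
First take the derived restriction to $a=0$. There $\cT$ becomes $T^*W$ and $\theta$ becomes the tautological form. Work locally on $U_\Sigma$, and let $M_!$, $M_\sharp$, $M_*$ be the Hodge modules $M_{\partial'}$ for $\partial'=\partial^{ev},\partial_D,\emptyset$. By \eqref{saito} and Proposition \ref{dv},
\[
\mathcal H^i(\cE_?|_{a=0})=\Phi(\mathcal H^ip_*M_?),\qquad \Phi=\mu_*(\gr(-)\otimes O(\rho)).
\]
The functor $\Phi$ is exact, and its nonzero values have dimension $\dim W$. Lemma \ref{topology} shows that $\cE_!\to\cE_\sharp$ is an isomorphism at $a=0$, and that $\cE_*|_{a=0}\in D^{\le0}$.

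If $D=0$, then $\cE_\sharp=\cE_*$. If $D\neq0$, consider the cone of $\cE_\sharp\to\cE_*$ at $a=0$. Its cohomology sheaves are extensions of values of $\Phi$, and they are supported on the image of $\cZ\cap\partial_D$. By Lemma \ref{zeros}(2) and Proposition \ref{flat}(2), that image has dimension less than $\dim W$ at $a=0$. So the cone vanishes at $a=0$.

All the complexes are equivariant for scaling of $(a,\psi)$. By Nakayama's lemma, $\cE_!\simeq\cE_\sharp\simeq\cE_*\in D^{\le0}$ everywhere.

The canonical bundle of $p^*\cT$ is $\omega_\cB\otimes\omega_W^{-1}$, and $\omega_W^{-1}\equiv O(2\rho)\otimes\xi^r$. Grothendieck duality and the self-duality of the Koszul complex therefore give
\[
\mathbb D\cE_*\equiv\cE_!\otimes\xi^{r-1}[\dim R].
\]
Since $\cE\in D^{\le0}$ is supported on $R$, the left side lies in $D^{\ge-\dim R}$. So $\cE$ is a sheaf, and it is Cohen--Macaulay of dimension $\dim R$. Its associated points are generic points of $R$, which lie over the generic point of $\fa$. There it is killed by the ideal of $R$, by Lemma \ref{zeros}. Hence $\cE$ is an $O_R$-module. The formula for $\cE^\vee$ follows from $\omega_R\equiv O$. \qed

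\section{The proof of the main theorem}

\subsection{Proof of Theorem \ref{base}}
The stack $\hig_\Sigma$ is smooth at each $E_a$, because $H^1(\Lambda_j\otimes\Lambda_k\otimes L)=0$. Since $h$ is flat, the map $R\to\cX_\Sigma$, $(a,F)\mapsto(E_a,F)$, is lci. The spectral curve of $E_a$ is the union of the curves $C_k$ defined by the $a_k$. It is reduced unless $a_j=a_k$ for some $j\ne k$, and this happens in codimension at least $3$. Let $R^{red}$ be the locus of reduced curves and $\cP_R$ the pullback of $\cP_\Sigma$ to it. By Lemma \ref{slice}, it is enough to extend $\cP_R$ to an MCM sheaf on $R$.

\emph{Step 1: the generic fiber of $\cP_R$.} Let $\eta$ be a geometric generic point of $\fa$. Then the $C_k$ are sections of $\pi$. They meet transversally over pairwise disjoint reduced divisors $Z_{jk}\in|L(\Sigma_j+\Sigma_k)|$, which avoid $D+\Sigma$. Let $\widetilde R$ be the stack of line bundles $M_k$ on the $C_k$ together with lines $\tau_z\subset M_{j,z}\oplus M_{k,z}$ for $z\in Z_{jk}$. Taking for $F$ the subsheaf of $\bigoplus M_k$ defined by the $\tau_z$ gives the normalization $\nu:\widetilde R\to R_\eta$. This is the classical presentation scheme; see \cite{FHHO} for its relation to Poincar\'e sheaves.

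If $F$ is not free at a node $z=\{x_1x_2=0\}$, its versal deformation there is the cokernel of $\left(\begin{smallmatrix}x_1&b_1\\ b_2&x_2\end{smallmatrix}\right)$ over $\{b_1b_2=0\}$. So $F|_z=O/b_1\oplus O/b_2$, which is the direct image of $\tau_z$ from the normalization. The sheaf $E_a$ equals $\Lambda\otimes I^\vee$, where $I$ is the ideal of the nodes and $\Lambda$ is a line bundle restricting to $\Lambda_k$ on $C_k$. Theorem \ref{arinkin}(2) gives
\begin{equation}\label{Peta}
\cP_R|_\eta\simeq\nu_*\Bigl(\sum_k\langle\Lambda_k,M_k\rangle+\sum_z\tau_z\Bigr).
\end{equation}

The connected components $\widetilde R_{\mathbf d}$ of $\widetilde R$ are indexed by the degrees of the $M_k$; we label them by $d_k-d_{k-1}=\deg M_k-\sum_{j>k}\deg Z_{jk}$. On each of them the global functions are constant. The diagonal torus in $\operatorname{Aut}(E_a)$ acts on \eqref{Peta} through the characters $(\deg M_k)_k$. So $\cP_R=\bigoplus\cP_{\mathbf d}$, a locally finite sum, where $\cP_{\mathbf d}$ is supported on the closure of $\nu(\widetilde R_{\mathbf d})$.

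Fix $\mathbf d$, and take $\mathcal U$ in 3.3 large enough to contain the image of $\widetilde R_{\mathbf d}$. We will prove that, over $\mathcal U$,
\begin{equation}\label{goal}
\cE|_{R^{red}}\equiv\cP_{\mathbf d}\otimes\xi^{1-r}.
\end{equation}
Since $\mathcal U$ can be arbitrarily large, Lemma \ref{mainlemma} then gives the theorem.

\emph{Step 2: the generic fiber of $\cE$.} We claim that $\cZ_\eta=\widetilde R_{\mathbf d}$, with $M_k=N_k(\sum_{j>k}Z_{jk})$. By Lemma \ref{zeros}, $\cZ_\eta$ is given by \eqref{flageq} inside $\cB^{\circ\circ}$. Away from the nodes, this says that $B_k$ is the sum of the first $k$ eigenlines of $\psi$. Near $z\in Z_{jk}$ with $j<k$, split off the other eigenlines and call the remaining rank two summand $B'$. What is left of the chain is a line bundle $N\to B'$ with $(\psi-a_j)N=0$ and $(\psi-a_k)B'\subset N\otimes L$. The two maps
\[
\frac{\psi-a_k}{a_j-a_k}:B'\to N(z),\qquad B'\to\det B'\otimes N^{-1}
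\]
embed $B'$ with colength one in the sum of their targets. Conversely, such an embedding determines $N=M_j(-z)$. Both constructions work in families, which proves the claim.

So $\cZ_\eta$ has the expected dimension, and $\cE|_\eta=\nu_*(\omega_\cB+O(\rho)+\cA)$. We now compute this line bundle. By \eqref{deligne}, the determinant of the tangent complex of $\cQ$ over $\Bun$ is
\[
\sum_{k<r}\bigl(\lambda(B_k^\vee\otimes B_{k+1})-\lambda(B_k^\vee\otimes B_k)\bigr)
=(r-1)\lambda(B)+\sum_{k<r}\langle K,\det B_k\rangle-\sum_{j<k}\langle N_j,N_k\rangle ,
\]
and $\sum_{j<k}\langle N_j,N_k\rangle=\lambda(\det B)-\sum_k\lambda(N_k)$. Moreover $O(\rho)=-\sum_{k<r}\langle D,\det B_k\rangle$. Hence
\[
\omega_\cQ+O(\rho)\equiv-\sum_k\lambda(N_k)-\sum_k(r-k)\langle L,N_k\rangle .
\]
The fibers of $\cB^{\circ\circ}\to\cQ$ are open in the product, over all $j$ and $x\in\Sigma_j$, of the spaces of quotient lines of $B_x/B_{j-1,x}$. Hence
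\[
\omega_{\cB/\cQ}=\sum_{j<k}\langle\Sigma_j,N_k\rangle-\sum_k(r-k)\langle\Sigma_k,N_k\rangle .
\]
On the other hand $\lambda(B)=\sum_k\lambda(M_k)-\sum_z(M_{j,z}+M_{k,z}-\tau_z)$, which gives
\[
\sum_z\tau_z\equiv-\sum_k\lambda(N_k)+\sum_{j<k}\langle L(\Sigma_j+\Sigma_k),N_k\rangle .
\]
Combining the last three formulas,
\[
\omega_\cB+O(\rho)-\sum_z\tau_z\equiv(1-r)\sum_k\langle L(\Sigma_k),N_k\rangle\equiv(1-r)\xi .
\]
Comparison with \eqref{Peta} proves \eqref{goal} over $\eta$. The isomorphism is unique up to a scalar, so it descends to $\C(\fa)$ by Hilbert's Theorem 90.

\emph{Step 3: vertical divisors.} The fibers of $R$ over divisors in $\fa$ can be reducible, so we must compare the two sheaves along each component. We use self-duality. Put $\cF_1=\cE|_{R^{red}}$, and let $\cF_2\equiv\cP_{\mathbf d}\otimes\xi^{1-r}$ be twisted so that there is an isomorphism $\alpha:\cF_1\to\cF_2$ over $\C(\fa)$. Note that $E_a^*=E_a$. By Lemma \ref{mainlemma} and \eqref{dual} there are isomorphisms
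\[
\cF_i\simeq\cF_i^\vee\otimes\xi^{1-r}\otimes\cN_i,\qquad\cN_i\in\Pic(\mathcal U).
\]

The bundle $\cN_1\otimes\cN_2^{-1}$ is trivial on $\widetilde R_{\mathbf d}$. Write it as a power of $\lambda(B)$ times a pullback from the Picard stack, as in 2.3. Varying one line $\tau_z$ shows that the power is zero. Varying $M_1$, with all $\tau_z$ coordinate lines, shows that the other factor is trivial. So $\cN_1\simeq\cN_2$, and $\alpha$ multiplies the pairing by a scalar $\gamma\in\C(\fa)^\times$.

Let $\Delta$ be a prime divisor in the support of the $\cF_i$ which does not dominate $\fa$. It is a component of the fiber over a prime divisor $\Delta_0\subset\fa$. At the generic point of $\Delta$ the sheaf $F$ is a line bundle, so $R\to\fa$ is smooth and both $\cF_i$ are invertible there. Thus $2\operatorname{ord}_\Delta\alpha=\operatorname{ord}_{\Delta_0}\gamma$, and $\operatorname{ord}_\Delta\alpha$ depends only on $\Delta_0$. After multiplying $\alpha$ by a rational function on $\fa$, it is an isomorphism in codimension one. Both sheaves are MCM, so \eqref{goal} follows. \qed

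\subsection{Proof of Theorem \ref{descent}}
In this subsection $L$ only needs to satisfy \eqref{standing}. We first remove one pole. Let $x\notin\Sigma$, $\Sigma'=\Sigma+x$ and $f=\pi^{-1}(x)$. The inclusion $H_\Sigma\subset H_{\Sigma'}$ sends $C$ to $C+f$.

There are two $\PP^{r-1}$-bundles $\hig^\uparrow$ and $\hig^\downarrow$ over $\hig_\Sigma$, obtained by enlarging $B$ or by shrinking $A$ at $x$. They are exchanged by transposition. Each is closed in $\hig_{\Sigma'}$ and cut out by $r$ equations; one of these vanishes identically if $L=K$ and $\Sigma=0$. By Proposition \ref{flat}, both are regularly embedded. On $\hig^\uparrow$ the spectral sheaves fit into
\begin{equation}\label{extension}
0\to F\to F'\to\xi_x\boxtimes O_f\to0,
\end{equation}
and $\xi_x$ has degree $-1$ along the fibers $\PP^{r-1}$. Put
\[
Y=\hig_{\Sigma'}\times_{H_{\Sigma'}}\hig_\Sigma\ \supset\ Y_0=\hig^\uparrow\times_{H_\Sigma}\hig_\Sigma .
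\]
These are Gorenstein of the same dimension. Let $\cP_0$ be the pullback of $\cP_\Sigma$ along the smooth surjection $Y_0\to\cX_\Sigma$. Modifying the second factor gives two $\PP^{r-1}$-bundles $p^\uparrow$ and $p^\downarrow$ over $Y$, regularly embedded in $\cX_{\Sigma'}$. Let $\cG^\uparrow$ and $\cG^\downarrow$ be the restrictions of $\cP_{\Sigma'}$ to them.

On $Y_0$, we write $\sim$ for isomorphism up to line bundles pulled back from the first factor and powers of the line bundle $\det B_x$ of the second factor.

\begin{lemma}\label{reduced}
Over the locus of reduced curves, $Rp^\uparrow_*\cG^\uparrow\sim\cP_0$.
\end{lemma}

\begin{proof}
The extensions \eqref{extension}, together with the split one, form a family of torsion free sheaves on $C+f$. It is parametrized by a vector bundle of rank $r$ and is equivariant for scaling. By Theorem \ref{arinkin}, the corresponding Poincar\'e sheaf is flat over this vector bundle, and its restriction to the zero section is a graded MCM sheaf $\bigoplus\cG_d$ on $Y$. Filtering by the degrees of generators, we find that $\cG^\uparrow$ has a finite filtration with quotients $p^{\uparrow*}\cG_d\otimes O_{p^\uparrow}(-d)$.

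An MCM sheaf which vanishes at all generic points is zero. At a generic point $(E',F)$ of $Y$, the sheaf $E'$ is a line bundle; let $d$ be its degree on $f$. Since $R^1\pi_*E'(-1)=0$ and $\pi_*E'$ is torsion free, we have $0\le d\le r-1$. Moreover $d=0$ exactly on $Y_0$. By \eqref{poincare} and \eqref{extension}, $\cG^\uparrow$ has degree $-d$ along $p^\uparrow$ there. Thus only $0\le d\le r-1$ occur, and $Rp^\uparrow_*\cG^\uparrow=\cG_0$ is a rank one MCM sheaf on $Y_0$.

Where $E'\in\hig^\uparrow$ is a line bundle, we have $E'|_C=E(f)$, and \eqref{poincare} gives $\cG_0\sim\cP_0$. Up to codimension two, the rest of $Y_0$ is the Cartier divisor on which the chosen line in $B_x$ is not cyclic for $\phi(x)$. This divisor has no vertical components. Over a general curve it is the union of $r$ distinct hyperplanes, indexed by $C\cap f$ and permuted transitively by monodromy. So it is reduced and irreducible on each connected component of $Y_0$. The two reflexive sheaves therefore differ by a multiple of it, and it is pulled back from the first factor.
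\end{proof}

Let $A\subset B'$ be a good pair for $\Sigma'$, and let $A\subset B\subset B'$ be the induced pair for $\Sigma$. We say that $A\subset B'$ \emph{satisfies $(V_x)$} if $R^ip^\uparrow_*\cG^\uparrow=0$ for $i>0$ at all points $((A,B',0),F)$ of $Y$.

\begin{lemma}\label{onestep}
\begin{enumerate}
\item[(1)] If $(V_x)$ holds, then $A\subset B$ is good, and near the points $((A,B',0),F)$ we have
$Rp^\downarrow_*(\cG^\downarrow\otimes\omega_{p^\downarrow})[r-1]\sim\cP_0$.
\item[(2)] If $\deg\Sigma\ge2r-2$, then $(V_x)$ holds.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace $Y$ by the open substack over which $\cP_{\Sigma'}$ is MCM along both projective bundles. It contains the points in question, and by \eqref{dual} it is stable under $F\mapsto F^*$. By Lemma \ref{reduced}, $p^\uparrow_*\cG^\uparrow\sim\cP_0$, since both sides are direct images from the locus of reduced curves. The first claim of (1) now follows from Lemmas \ref{bundle} and \ref{goodness}. The second follows from relative duality and \eqref{dual}.

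For (2), let $Z$ be the union of the supports of the higher direct images and of their images under $F\mapsto F^*$. Suppose $Z\neq\emptyset$. Let $y$ be a generic point of $Z$ on a smooth chart, $c=\dim O_{Y,y}$, and $S^\circ$ the punctured spectrum. By Lemma \ref{reduced} and \eqref{codim}, $c\ge 2r$. On $S^\circ$ the complex $Rp^\uparrow_*\cG^\uparrow$ is the MCM sheaf $\cP_0$. Lemma \ref{bundle} gives
\begin{equation}\label{stalk}
(R^ip^\uparrow_*\cG^\uparrow)_y=H^i(S^\circ,\cP_0)\qquad(i\le c-2).
\end{equation}
The fibers of $p^\uparrow$ have dimension $r-1$, so $H^i(S^\circ,\cP_0)=0$ for $r\le i\le c-2$. The same argument at the transposed point gives this vanishing for $\cP_0^\vee$. By \eqref{punctured}, $H^i(S^\circ,\cP_0)$ then also vanishes for $1\le i\le c-1-r$. This range contains $1\le i\le r-1$. By \eqref{stalk} the higher direct images vanish at $y$, and likewise at the transposed point. This contradicts $y\in Z$.
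\end{proof}

Now let $A\subset B$ be as in Theorem \ref{descent}. For $I\subset\Sigma$, let $B_I\subset B$ be the subsheaf with $B_I/A\simeq O_I$. We show by descending induction on $I$ that $A\subset B_I$ is good and satisfies $(V_x)$ for all $x\in I$. For $I=\Sigma$ this is Lemma \ref{onestep}(2).

Assume the statement for $I$, and let $x'\in I$. The pair for $I-x'$ is good by Lemma \ref{onestep}(1). Let $x\in I-x'$. Over $\hig_I\times_{H_I}\hig_{I-x-x'}$, form the $\PP^{r-1}\times\PP^{r-1}$-bundle which modifies the second factor by enlarging $B$ at $x$ and shrinking $A$ at $x'$. Restrict $\cP_I$ to it, twist by the relative canonical bundle of the second $\PP^{r-1}$, and push forward. We compute the result near the points $((A,B_I,0),F)$ in two ways.

Push forward first at $x$. By $(V_x)$ for $I$ and base change, this gives a complex in $D^{\le0}$. So the result lies in $D^{\le r-1}$.

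Push forward first at $x'$. By Lemma \ref{onestep}(1), the result is a smooth pullback of the complex $Rp^\uparrow_*\cG^\uparrow$ attached to $I-x'$ and $x$, twisted by a line bundle and shifted by $[1-r]$. Here we use that $\det B_{x'}$ does not depend on the modification at $x$.

Comparing the two gives $(V_x)$ for $I-x'$. The case $I=\emptyset$ is the theorem. \qed

\subsection{Proof of Theorem \ref{main}}
Uniqueness was noted in 3.2. Flatness over the smooth locus follows from the MCM property and the flatness of $h$. It remains to show that every bundle is good.

\medskip\noindent\emph{Case (b).} Every bundle degenerates to a sum of line bundles. After a twist this sum has the form $\bigoplus\Lambda_i^{-1}$ with $\deg\Lambda_i\ge2g+2$. Choose general $\Sigma_i\in|\Lambda_i^2|$. Then $\deg\Sigma\geq 4r$, and we conclude by Theorem \ref{base}, Theorem \ref{descent} and Lemma \ref{goodness}.

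This covers $L=K$ and all $L$ when $g\le1$. From now on $g\ge2$ and $l\ge2g-1$.

\medskip\noindent\emph{Case (a).} Case (b) covers all $L$ of large degree. So it suffices to deduce the theorem for $L$ from the theorem for $L(x)$. Mark the objects for $L(x)$ by $+$. We use the comparison of amplitude and codimension employed in \cite{A,Li}.

The inclusion $\hig\subset\hig^+$ is a regular embedding of codimension $4$. Put $Y=\hig^+\times_{H^+}\hig$. Then $\cX=\hig\times_H\hig$ has codimension one in $Y$. The colength one subsheaves $F'\subset F$ at $x$ form a $\PP^1$-bundle over $\hig$, with $O(1)=F/F'$. The map $(F,F')\mapsto F'\in\hig^+$ is lci, because its source is cut out of a $\PP^1$-bundle over $\hig^+$ by four equations and has the expected dimension. Let $p$ be the induced $\PP^1$-bundle over $Y$, and put $\cG=\cP^+(E,F')\otimes O(-1)$. This sheaf is MCM.

For a general point of $H$, the curve $C^+$ has a single node $z$, lying over $x$, and its normalization is $C$. On $Y\setminus\cX$ the sheaf $E$ is free at $z$, and it is a line bundle outside codimension two. So \eqref{poincare} gives $\cP^+(E,F')\simeq\cP^+(E,F)\otimes E_z^{-1}$ on $Y\setminus\cX$. Hence $Rp_*\cG$ is supported on $\cX$. By Lemma \ref{bundle}, $p_*\cG=0$, and $R^1p_*\cG$ is Cohen--Macaulay of dimension $\dim\cX$.

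We identify this sheaf over the generic point of $H$. The map $(N,z')\mapsto N\otimes I_{z'}^\vee$ is a smooth cover of $\J(C^+)$. By Theorem \ref{arinkin}(2), $\cG$ becomes $F'|_{z'}\otimes O(-1)$ on this cover, up to a line bundle which is trivial along $p$. The sequence $0\to F'\to F\to O_z\boxtimes O(1)\to0$ now shows that $R^1p_*\cG$ is a line bundle on $\cX$.

Over $\cX$, let $\Delta$ be the divisor of eigenlines in the $\PP^1$-bundle. It is irreducible on each connected component, and $O(\Delta)=\omega_p^{-1}$. Off $\Delta$, the sheaf $F'$ is a line bundle on $C^+$ which pulls back to $F$ on $C$, so $\cG=p^*\cP$ by \eqref{poincare}. Thus $\cG$ modulo torsion is $p^*\cP\otimes\omega_p^k$ over $\cX$. Since $R^1p_*\cG$ has rank one, $k=1$ and $R^1p_*\cG\simeq\cP$ over the generic point of $H$.

Nonintegral spectral curves have codimension $l\ge2$ in $H$. So, by \cite{AIK}, every prime divisor of $\cX$ which does not dominate $H$ is principal on its connected component. Hence $R^1p_*\cG\simeq\cP$ everywhere, and $\cP$ is MCM.

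\medskip\noindent\emph{Case (c).} Form $\cX$ and the direct image $\cP$ of Arinkin's sheaf in the family over $\Pic^l(X)$. This family is flat by the dimension count of Proposition \ref{flat}. Let $Z$ be the non-MCM locus of $\cP$. Choose $L_0=K(D)$ of degree $l$ with $D$ reduced. By \eqref{codim}, nonreduced curves have codimension at least $3$. So case (b) and Lemma \ref{slice} show that $Z$ misses the fiber over $L_0$.

Suppose that a component of $Z$ dominates $\Pic^l(X)$. After scaling, $Z$ contains a pair of bundles with zero Higgs fields, defined over a finite extension of the function field of $\Pic^l(X)$. Choose a discrete valuation ring of this field centered at $L_0$. Both bundles extend over it. As $Z$ is closed, it meets the fiber over $L_0$, a contradiction.

So the countably many components of $Z$ map into proper closed subsets of $\Pic^l(X)$. For $L$ outside these subsets, the restriction of $\cP$ to the fiber over $L$ is the required MCM extension. \qed

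\begin{thebibliography}{99}

\bibitem{A} D. Arinkin. \emph{Autoduality of compactified Jacobians for curves with plane singularities}. J. Algebraic Geom. 22 (2013), 363--388.

\bibitem{MRV} M. Melo, A. Rapagnetta and F. Viviani. \emph{Fourier--Mukai and autoduality for compactified Jacobians, II}. Geom. Topol. 23 (2019), 2335--2395.

\bibitem{Li} M. Li. \emph{Construction of the Poincar\'e sheaf on the stack of rank $2$ Higgs bundles}. arXiv:1801.02993.

\bibitem{Li0} M. Li. \emph{Construction of the Poincar\'e sheaf on the stack of rank two Higgs bundles of $\PP^1$}. arXiv:1709.05292.

\bibitem{Fang} D. Fang. \emph{On Fourier--Mukai transforms of upward flows for Hitchin systems}. arXiv:2504.04309.

\bibitem{PT} T. P\u adurariu and Y. Toda. \emph{The Dolbeault geometric Langlands conjecture via limit categories}. Preprint, 2025.

\bibitem{T1} Y. Toda. \emph{A proof of Dolbeault geometric Langlands for $\mathrm{GL}_2$ with reduced spectral curves}. arXiv:2602.09359.

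\bibitem{T2} Y. Toda. \emph{The Dolbeault geometric Langlands correspondence for type $A$ groups beyond the elliptic locus}. arXiv:2606.28878.

\bibitem{Bai} D. Z. Bai. \emph{Arinkin's sheaf and Hilbert schemes}. arXiv:2611.26699.

\bibitem{Lau} G. Laumon. \emph{Faisceaux automorphes li\'es aux s\'eries d'Eisenstein}. In Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

\bibitem{Gi} V. Ginzburg. \emph{Isospectral commuting variety, the Harish-Chandra $\mathcal D$-module, and principal nilpotent pairs}. Duke Math. J. 161 (2012), 2023--2111.

\bibitem{SGA} A. Grothendieck. \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}. North-Holland, 1968.

\bibitem{S1} M. Saito. \emph{Modules de Hodge polarisables}. Publ. RIMS 24 (1988), 849--995.

\bibitem{S2} M. Saito. \emph{Mixed Hodge modules}. Publ. RIMS 26 (1990), 221--333.

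\bibitem{Wu} L. Wu. \emph{Vanishing and injectivity for $\mathbf R$-Hodge modules and $\mathbf R$-divisors}. arXiv:1809.03469.

\bibitem{DV} D. Davis and K. Vilonen. \emph{Unitary representations of real groups and localization theory for Hodge modules}. Ann. of Math., to appear; arXiv:2309.13215.

\bibitem{De} P. Deligne. \emph{Le d\'eterminant de la cohomologie}. Contemp. Math. 67 (1987), 93--177.

\bibitem{BH} I. Biswas and N. Hoffmann. \emph{The line bundles on moduli stacks of principal bundles on a curve}. Doc. Math. 15 (2010), 35--72.

\bibitem{CL} P.-H. Chaudouard and G. Laumon. \emph{Un th\'eor\`eme du support pour la fibration de Hitchin}. Ann. Inst. Fourier 66 (2016), 711--727.

\bibitem{Ku} A. Kuznetsov. \emph{Laumon's resolution of Drinfeld's compactification is small}. Math. Res. Lett. 4 (1997), 349--364.

\bibitem{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris. \emph{Geometry of algebraic curves, I}. Springer, 1985.

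\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne. \emph{Faisceaux pervers}. Ast\'erisque 100 (1982).

\bibitem{FHHO} E. Franco, R. Hanson, J. Horn and A. Oliveira. \emph{Fourier--Mukai transforms and normalisation of nodal curves}. arXiv:2405.11860.

\bibitem{AIK} A. Altman, A. Iarrobino and S. Kleiman. \emph{Irreducibility of the compactified Jacobian}. In Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977, 1--12.

\end{thebibliography}
\end{document}
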